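\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\div{\operatorname{div}}
\def\rr{\mathbb{R}}
\def\uu{\mathbf{u}}
\def\BE{B^{\mathbb{E}}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\LL{\mathcal{L}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Sharp Stability of the Positive Mass Theorem]{Sharp Stability of the Positive Mass Theorem Under Ricci Curvature Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal rate of Gromov-Hausdorff stability for the positive mass theorem under a Ricci lower bound, in every dimension $n\geq3$. Consider a complete asymptotically flat manifold of mass $m$ with nonnegative scalar curvature and $\Ric\geq-(n-1)\kappa$. If $\kappa m^{2/(n-2)}$ lies below a dimensional threshold, we prove that the manifold is diffeomorphic to $\rr^n$, and we bound the distance from its geodesic balls to Euclidean balls. For fixed $\kappa$ and fixed radius, the bound has order $\sqrt{m\log(1/m)}$ when $n=3$ and $m^{2/(n+1)}$ when $n\geq4$. Scalar-flat examples attain these rates. In dimension three the threshold is $\kappa m^2=1/27$, and this constant is also sharp. No topological, spin, or uniform asymptotic hypothesis is made. The proof rests on a linear estimate for the distortion of harmonic almost splitting maps.
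\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A complete asymptotically flat manifold of nonnegative scalar curvature cannot have negative ADM mass, and its mass vanishes only if it is Euclidean space. This is the Riemannian positive mass theorem. The associated \emph{stability problem}, raised by Huisken-Ilmanen \cite[Section 9]{HI}, asks in what sense a manifold of small mass resembles Euclidean space. Kazaras, Khuri, and Lee \cite{KKL} showed that a lower bound on Ricci curvature leads to an answer in the Gromov-Hausdorff topology. Here we ask how fast the convergence is, and how much negative Ricci curvature can be tolerated.

\begin{definition}\label{def:AF}
A smooth connected Riemannian manifold $(M^n,g)$, $n\geq3$, is \emph{asymptotically flat} if $R_g$ is integrable and, outside a compact set, $M$ consists of finitely many ends, each diffeomorphic to the exterior of a Euclidean ball, on which
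\begin{equation}
\partial^\beta(g_{ij}-\delta_{ij})=O(|x|^{-\tau-|\beta|}),\qquad |\beta|\leq2,
\end{equation}
for some $\tau>\frac{n-2}{2}$. One end is distinguished, and its \emph{ADM mass} is
\begin{equation}
m=\lim_{r\to\infty}\frac{1}{2(n-1)\omega_{n-1}}\int_{|x|=r}\sum_{i,j}(g_{ij,i}-g_{ii,j})\frac{x^j}{|x|},
\end{equation}
where $\omega_{n-1}$ is the area of the unit sphere.
\end{definition}

The positive mass theorem is due to Schoen-Yau \cite{SY} and, for spin manifolds, Witten \cite{Witten}. For arbitrary dimensions see Schoen-Yau \cite{SY2} and Brendle-Wang \cite{BW}. Small mass by itself does not give Gromov-Hausdorff control, because of horizons and deep thin wells \cite{LS}. Dong-Song \cite{DS} proved convergence in dimension three after the removal of a region with small boundary area, and Wang-Zhang \cite{WZ} recently did so in all dimensions.

Under a Ricci lower bound nothing has to be removed. The theorem of \cite{KKL} gives pointed convergence to $\rr^3$ for orientable 3-manifolds with mass tending to zero, a fixed Ricci lower bound, uniform asymptotics, and trivial second homology. Dong \cite{Dong} removed the homological assumption, and Bryden-Xie \cite{BX} treated spin manifolds of any dimension. Both keep the uniform asymptotics and the fixed Ricci bound, and their convergence statements carry no rate. For integral curvature hypotheses see \cite{ABK,DS2}.

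To state our main theorem, set
\begin{equation}\label{e:D}
\DD_\kappa(m,r):=
\begin{cases}
\sqrt{mr\log(e+\kappa^2r^5/m)}& \text{if } n=3,\\[2pt]
\left(\kappa^{n-3}m^2r^{n-1}\right)^{\frac{1}{n+1}}& \text{if } n\geq4.
\end{cases}
\end{equation}
Geodesic balls $B_r(p)$ carry the distance of $M$, and $\BE_r(z)$ denotes a Euclidean ball.

\begin{theorem}\label{t:main}
There are constants $\varepsilon_n>0$, with $\varepsilon_3=\frac1{27}$, for which the following holds. Fix $\kappa>0$ and $\theta\in(0,1)$. Let $(M^n,g)$ be a complete asymptotically flat manifold of mass $m>0$ satisfying
\begin{enumerate}
\item $R_g\geq0$;
\item $\Ric(g)\geq-(n-1)\kappa g$;
\item $\kappa m^{\frac{2}{n-2}}\leq\theta\varepsilon_n$.
\end{enumerate}
Then $M$ is diffeomorphic to $\rr^n$, and for every $p\in M$ and every $r\geq(m/\kappa^2)^{\frac1{n+2}}$,
\begin{equation}\label{e:main}
d_{GH}\left(B_r(p),\BE_r(0)\right)\leq C(n,\theta)\,\DD_\kappa(m,r).
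\end{equation}
\end{theorem}

In particular, the Ricci bound may degenerate along a sequence, and the base points are arbitrary.

\begin{corollary}\label{c:seq}
Let $(M_l^n,g_l)$ be complete asymptotically flat manifolds with $R_{g_l}\geq0$, $\Ric(g_l)\geq-(n-1)\kappa_lg_l$, and masses $m_l\to0$. If $\limsup\kappa_lm_l^{2/(n-2)}<\varepsilon_n$, then for any points $p_l\in M_l$ the sequence $(M_l,g_l,p_l)$ has pointed Gromov-Hausdorff limit $\rr^n$.
\end{corollary}

This contains the main theorem of \cite{KKL} and the extensions of it in \cite{Dong,BX} described above. The two-ended Schwarzschild manifolds show that the scale-invariant condition (3) is needed in every dimension. Corvino \cite{Corvino} earlier obtained trivial topology in dimension three from a bound on the mass in terms of sectional curvature. The number $\frac1{27}$ comes from the photon sphere: among the symmetric spheres of a Schwarzschild 3-manifold, the largest value of $H^2/4$ is $1/(27m^2)$. Our second result shows that neither the rate nor this number can be improved.

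\begin{theorem}\label{t:sharp}
\begin{enumerate}
\item[(i)] For each $n\geq3$ there is $c>0$ with the following property. Whenever $\kappa,\mu,r>0$ satisfy $\kappa\mu^{2/(n-2)}\leq c$ and $\mu\leq c\kappa^2r^{n+2}$, there is a complete, scalar-flat, asymptotically flat metric on $\rr^n$ with sectional curvatures in $[-\kappa,\kappa]$ and mass at most $\mu$, and a point $p$, such that
\[
d_{GH}\left(B_r(p),\BE_r(0)\right)\geq c\,\DD_\kappa(\mu,r).
\]
\item[(ii)] There are complete asymptotically flat metrics $g_l$ on $\rr^3$ with $R_{g_l}\geq0$, $\Ric(g_l)\geq-2\kappa_lg_l$, $m_l\to0$, and $\kappa_lm_l^2<\frac1{27}$ for every $l$, whose unit balls about the origin converge to an interval.
\end{enumerate}
\end{theorem}

We do not determine the best $\varepsilon_n$ for $n\geq4$, nor the optimal estimate at radii below $(m/\kappa^2)^{1/(n+2)}$.

The proof of Theorem \ref{t:main} has three ingredients. The first is a global isoperimetric inequality, which takes the place of uniform asymptotics. For $n=3$ it comes from inverse mean curvature flow, by playing the scalar and Ricci bounds against each other in the spirit of Bray's volume comparison theorem \cite{Bray}. For $n\geq4$ we deduce it from the excision theorem in the preprint \cite{WZ}.

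The second is an $L^2$ Hessian bound for harmonic coordinates. For $n=3$ this follows from the mass inequality of \cite{BKKS}, as in \cite{KKL}. For $n\geq4$ we adapt to harmonic functions the conformal graph deformation that \cite{WZ} performs on minimal graphs, and apply the positive mass theorem to the deformed metric.

The third is Theorem \ref{t:linear}, which bounds the distance distortion of a harmonic almost splitting map \emph{linearly} by the $L^1$ error of its Gram matrix. The argument of Cheeger-Colding \cite{CC}, made quantitative in \cite{Xu}, gives a small power of this error. Our proof instead uses test functions modeled on the monotonicity formula for stationary varifolds \cite{Allard}.

Section \ref{sec2} collects background results. The three ingredients are established in Sections \ref{sec3}, \ref{sec4}, and \ref{sec5}. They are combined in Section \ref{sec6} to prove Theorem \ref{t:main} and Corollary \ref{c:seq}, and the examples of Theorem \ref{t:sharp} are constructed in Section \ref{sec7}.

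\section{Background}\label{sec2}

Unless otherwise indicated, $C$ and $c$ denote positive constants depending only on $n$ and, when $n=3$, on $\theta$. We write $\fint$ for an average, $f_+=\max(f,0)$, and $2^*=\frac{2n}{n-2}$. The following facts are standard; see \cite{SC} for (a), (c), and (d), \cite{Buser} for (b), and \cite{CC} for (e).

\begin{theorem}[Local consequences of a Ricci lower bound]\label{t:local}
Let $(M^n,g)$ be complete with $\Ric(g)\geq-(n-1)g$, and let $B_s=B_s(p)$ with $s\leq s_0$. With constants depending on $n$ and $s_0$:
\begin{enumerate}
\item[(a)] $|B_s|\leq Cs^n$, and $|B_t|\geq c(t/s)^n|B_s|$ for $t\leq s$.
\item[(b)] $\min(|B_s\cap E|,|B_s\setminus E|)\leq Cs|B_s\cap\partial E|$ for smooth regions $E$.
\item[(c)] For $k=1,2$ and Lipschitz $f$ compactly supported in $B_s$,
\[
\Big(\fint_{B_s}|f|^{\frac{nk}{n-k}}\Big)^{\frac{n-k}{n}}\leq C\fint_{B_s}\left(s^k|\nabla f|^k+|f|^k\right).
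\]
\item[(d)] If $f\geq0$ and $\Delta f\geq-2(n-1)f-a$ weakly on $B_s$, where $a\geq0$ is a constant, then $\sup_{B_{s/2}}f\leq C(\fint_{B_s}f+as^2)$.
\item[(e)] There is a cutoff function supported in $B_s$ and equal to $1$ on $B_{s/2}$ whose Laplacian is bounded by $Cs^{-2}$.
\end{enumerate}
\end{theorem}

For a map $\uu=(u^1,\ldots,u^n)$ with harmonic components, let $A=(\langle\nabla u^i,\nabla u^j\rangle)$ be its Gram matrix. If $\Ric(g)\geq-(n-1)\eta g$, the Bochner formula gives
\begin{equation}\label{e:bochner}
\Delta A(a,a)\geq2|\nabla^2(a\cdot\uu)|^2-2(n-1)\eta A(a,a),\qquad a\in\rr^n.
\end{equation}

\begin{theorem}[Canonical Reifenberg theorem \cite{CC,CC2,CJN}]\label{t:CJN}
There are $\eta_0(n)\in(0,1)$ and $K(n)\geq8$ with the following property. Let $(M^n,g)$ be complete with $\Ric(g)\geq-(n-1)\eta g$, where $\eta>0$, and let $\uu:B_{Ks}(y)\to\rr^n$ be harmonic with $A\leq I$. If
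\begin{equation}\label{e:E}
\EE(y,s):=\eta s^2+\fint_{B_{Ks}(y)}\tr(I-A)\leq\eta_0,
\end{equation}
then $\uu$ maps $B_{2s}(y)$ diffeomorphically onto an open set containing the closure of $\BE_s(\uu(y))$.
\end{theorem}

Indeed, \eqref{e:bochner} and Theorem \ref{t:local}(e) make $s^2\fint_{B_{Ks/2}}|\nabla^2\uu|^2$ small, so $\uu$ is an almost splitting map into $\rr^n$. By Cheeger-Colding theory, $B_{16s}(y)$ is then close to a Euclidean ball. By \cite[Theorem 7.10]{CJN}, $\uu$ is a diffeomorphism on $B_{4s}(y)$ with bi-H\"older constant and exponent close to $1$ at that scale. In particular $|\uu-\uu(y)|>s$ on $\partial B_{2s}(y)$, which gives the statement about the image.

Next let $(M^3,g)$ be complete and asymptotically flat with $R_g\geq0$. By \cite[Lemma 4.1]{HI} there are two possibilities.
\begin{enumerate}
\item[(A)] $M$ is diffeomorphic to $\rr^3$ and contains no compact minimal surface. Given a smooth bounded connected open set $E$, let $N_0$ be the boundary of its strictly minimizing hull. Then $N_0$ is connected, and $\int_{N_0}H^2\leq\int_{\partial E}H_+^2$ by \cite[(1.15)]{HI}.
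\item[(B)] The distinguished end lies in an exterior region bounded by a nonempty union of minimal spheres. Let $N_0$ be one of them.
\end{enumerate}

\begin{theorem}[Weak inverse mean curvature flow \cite{HI}]\label{t:HI}
In either case there are surfaces $N_t$, $t\geq0$, starting at $N_0$, such that $e^{-t}|N_t|$ is finite and nondecreasing, and
\begin{gather}
\int_{N_t}H^2\leq\int_{N_0}H^2-2\int_0^t\int_{N_s}\Ric(\nu,\nu)\,ds,\label{e:growth}\\
\sqrt{\frac{|N_t|}{16\pi}}\left(1-\frac1{16\pi}\int_{N_t}H^2\right)\leq m.\label{e:hawking}
\end{gather}
\end{theorem}

Inequality \eqref{e:growth} is \cite[Growth Formula 5.7]{HI}, with the Euler characteristic eliminated by the Gauss-Bonnet formula and the nonnegative terms dropped. In case (B) the flow makes finitely many jumps over the other spheres, at which the area does not decrease and $\int H^2$ does not increase \cite[Section 6]{HI}. Inequality \eqref{e:hawking} follows from Geroch monotonicity and a comparison at infinity, which was extended to all $\tau>\frac12$ in \cite{BFM}.

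In higher dimensions we will use the density theorem \cite{Lee,LLU}. It says that a complete asymptotically flat metric with $R_g\geq0$ can be approximated, uniformly and in mass, by such metrics with harmonically flat ends. This theorem, and with it the positive mass theorem, remains valid if the decay condition is weakened to $g-\delta\in W^{2,q}_{-\tau}$ with $q>n$.

\begin{theorem}[Wang-Zhang excision \cite{WZ}]\label{t:WZ}
Let $(M^n,g)$ be orientable, complete, and asymptotically flat, with $R_g\geq0$ and $m>0$. There are a closed region $E\subset M$ with smooth compact boundary, whose only end is the distinguished one, and an embedding $\Phi:E\to\rr^n$, such that
\[
|\partial E|\leq C(n)m^{\frac{n-1}{n-2}},\qquad\tfrac12g\leq\Phi^*\delta\leq2g.
\]
\end{theorem}

This is \cite[Theorem 1.2]{WZ} with its small parameter fixed in terms of $n$. It is stated there for harmonic asymptotics, and the version above follows by the density theorem.

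Finally, suppose that $M$ has one end. After decreasing $\tau$, there is a harmonic map $\uu:M\to\rr^n$ with $u^i-x^i\in W^{3,q}_{1-\tau}$ for all $q<\infty$. Near infinity it is an asymptotic chart, in which the mass may be computed \cite{Bartnik,Lee}. We call $\uu$ the \emph{harmonic coordinates}, and we call $u=a\cdot\uu$ \emph{asymptotically linear} when $|a|=1$.

\begin{theorem}[Mass inequality \cite{BKKS}]\label{t:BKKS}
If $g$ is a complete asymptotically flat metric on $\rr^3$ with $R_g\geq0$, and $u$ is an asymptotically linear harmonic function, then $\int|\nabla^2u|^2/|\nabla u|\leq16\pi m$.
\end{theorem}

\section{A Uniform Isoperimetric Inequality}\label{sec3}

\textbf{Convention:} in Sections \ref{sec3}, \ref{sec4}, and \ref{sec6}, $(M,g)$ satisfies the hypotheses of Theorem \ref{t:main}. That theorem is invariant under scaling, so we take $\kappa=1$, and we put $\ell:=m^{1/(n+2)}$. For $n\geq4$ the number $\varepsilon_n<1$ will be decreased finitely many times, so that $m$ is as small as needed in terms of $n$. In all dimensions $m<1$.

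\begin{proposition}\label{p:iso}
The manifold $M$ is orientable and has one end, and if $n=3$ it is diffeomorphic to $\rr^3$. Every smooth bounded open set $\Omega\subset M$ satisfies
\begin{equation}\label{e:iso}
|\Omega|^{\frac{n-1}{n}}\leq C|\partial\Omega|.
\end{equation}
\end{proposition}

\begin{proof}[Proof for $n=3$]
Let $N_t$ be as in Theorem \ref{t:HI}, and let $t_*=\inf\{t\geq0:|N_t|>36\pi m^2\}$. Since $e^{-t}|N_t|$ is nondecreasing, $t_*$ is finite and $\int_0^{t_*}|N_s|\,ds\leq36\pi m^2$. For $t>t_*$, \eqref{e:hawking} gives $\int_{N_t}H^2\geq\frac{16\pi}{3}$. Letting $t\downarrow t_*$ in \eqref{e:growth} and using $\Ric\geq-2g$, we find
\begin{equation}
\int_{N_0}H^2\geq\frac{16\pi}{3}-144\pi m^2=\frac{16\pi}{3}(1-27m^2)\geq\frac{16\pi}{3}(1-\theta)=:w_0.
\end{equation}
This rules out case (B). Thus $M\cong\rr^3$, and
\begin{equation}\label{e:willmore}
\int_{\partial E}H_+^2\geq w_0
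\end{equation}
for all nonempty smooth bounded open sets $E$, as one sees by passing to a component. By approximation in $C^1\cap W^{2,2}$, the same holds when $\partial E$ is $C^{1,1}$.

Given $\Omega$, let $E$ minimize $|\partial E|/|E|$ among subsets of $\Omega$, and let $\lambda$ be the minimum. By the regularity theory for obstacle problems, $\partial E$ is $C^{1,1}$. Inward variations show that $H\leq\lambda$ almost everywhere. Hence \eqref{e:willmore} yields
\[
w_0\leq\lambda^2|\partial E|=\lambda^3|E|\leq\lambda^3|\Omega|\leq|\partial\Omega|^3/|\Omega|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof for $n\geq4$]
Suppose first that $M$ is orientable. Take $E$ from Theorem \ref{t:WZ}, and let $\epsilon$ be the small upper bound for $|\partial E|$ given there. The Euclidean isoperimetric inequality, pulled back by $\Phi$, gives
\begin{equation}\label{e:isoE}
|\Omega\cap E|^{\frac{n-1}{n}}\leq C_0\left(|\partial\Omega\cap E|+\epsilon\right)
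\end{equation}
for bounded sets of finite perimeter. In particular, $V_x(s):=|B_s(x)\cap E|$ satisfies $V_x^{(n-1)/n}\leq C_0(V_x'+\epsilon)$ for almost every $s$.

Assume that $V_x(1)\geq\epsilon$. Since $\epsilon$ is small, $V_x^{(n-1)/n}\leq2C_0V_x'$ on $[1,2]$, and so $V_x(2)\geq c$. Theorem \ref{t:local}(a),(b) then gives
\begin{equation}\label{e:noncollapse}
|B_1(x)|\geq c,\qquad|B_2(x)\setminus E|\leq C|B_2(x)\cap\partial E|.
\end{equation}
Consequently $V_x(1)\geq c-C\epsilon>2\epsilon$. The set $\{x:V_x(1)\geq\epsilon\}$ is therefore both open and closed. It contains points far out in the distinguished end, so \eqref{e:noncollapse} holds for all $x\in M$.

Summing over a maximal $1$-separated set, whose balls of radius $2$ have bounded overlap, we obtain $|M\setminus E|\leq C\epsilon$. Thus $M$ has only one end. If $M$ were not orientable, this argument would apply to its orientation cover, which has at least two ends. So $M$ is orientable.

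A partition of unity, \eqref{e:noncollapse}, and Theorem \ref{t:local}(c) with $k=1$ give $|\Omega|^{(n-1)/n}\leq C(|\partial\Omega|+|\Omega|)$. This proves \eqref{e:iso} when $|\Omega|$ is below some $c_1(n)$. If $|\Omega|\geq c_1$ and $\epsilon$ is small, then $|\Omega\cap E|\geq\frac12|\Omega|$ and the term $C_0\epsilon$ in \eqref{e:isoE} can be absorbed on the left.
\end{proof}

We record the standard consequences of \eqref{e:iso}; see \cite{SC}. For all $s>0$ and all locally Lipschitz $f$ tending to zero at infinity,
\begin{equation}\label{e:sob}
|B_s(x)|\geq cs^n,\qquad\|f\|_{L^{2^*}}\leq C\|\nabla f\|_{L^2},\qquad G(x,y)\leq Cd(x,y)^{2-n},
\end{equation}
where $G$ is the minimal positive Green's function.

\section{Estimates for Harmonic Coordinates}\label{sec4}

Our aim here is a global gradient bound and an $L^2$ Hessian bound for $\uu$. Let $\Lambda\in[1,\infty)$ be the supremum of $|\nabla u|$ over $M$ and over all asymptotically linear $u$. We begin with a substitute for Theorem \ref{t:BKKS} in higher dimensions.

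\begin{lemma}\label{l:mass}
For each asymptotically linear harmonic function $u$ there is a function $0<\phi\leq1$, tending to $1$ at infinity, such that
\begin{equation}\label{e:mass}
\int_M\left(|\nabla\phi|^2+\Lambda^{-2}\phi^2|\nabla^2u|^2\right)dV\leq Cm.
\end{equation}
\end{lemma}

\begin{proof}
Put $t=(2\Lambda^2)^{-1}$, $w=\sqrt t\,u$, $s=|\nabla w|$, $Q=1-s^2\in[\frac12,1]$, and $\psi=\frac12\log Q$. Consider the metrics
\begin{equation}
\hat g=g+Q^{-1}dw^2,\qquad\bar g=Q^{\frac1{n-1}}\hat g,
\end{equation}
both of which lie between $\frac12g$ and $2g$.

We first compute their scalar curvatures. Where $s>0$, write $g=N^2dw^2+\gamma$, with $N=1/s$ and $\gamma$ the metric on the level sets. Let $\nu$, $\mathrm{II}$, and $H$ be the unit normal, second fundamental form, and mean curvature of the level sets. Then
\[
R_g=R_\gamma-2N^{-1}\Delta_\gamma N-2\nu(H)-H^2-|\mathrm{II}|^2,
\]
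and $H=-\nu(s)/s$ because $w$ is harmonic. Passing to $\hat g$ multiplies $N$ by $e^{-\psi}$, and multiplies $\nu$, $\mathrm{II}$, and $H$ by $e^\psi$. Writing $\nabla^T$ for the tangential gradient, we obtain
\begin{align*}
R_{\hat g}-R_g&=2\Delta_\gamma\psi-2|\nabla^T\psi|^2+4Q^{-1}|\nabla^Ts|^2-2s\,\nu\nu s+(\nu s)^2+s^2|\mathrm{II}|^2,\\
\Delta_{\hat g}\psi&=\Delta_\gamma\psi-|\nabla^T\psi|^2+Q^{-1}|\nabla^Ts|^2-s\,\nu\nu s-Q(\nu\psi)^2.
\end{align*}
Since $|\nabla^2w|^2=s^2|\mathrm{II}|^2+2|\nabla^Ts|^2+(\nu s)^2$ and $\nabla\psi=-sQ^{-1}\nabla s$, it follows that
\[
R_{\hat g}-2\Delta_{\hat g}\psi=R_g+|\nabla^2w|^2+2Q|\nabla\psi|^2.
\]
This holds on all of $M$, because $\{s>0\}$ is dense by unique continuation. The conformal change formula and $2Q\geq1$ now give
\begin{equation}\label{e:Rbar}
Q^{\frac1{n-1}}R_{\bar g}=R_g+|\nabla^2w|^2+2Q|\nabla\psi|^2-\tfrac{n-2}{n-1}|d\psi|_{\hat g}^2\geq|\nabla^2w|^2.
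\end{equation}
The equality also shows that $R_{\bar g}$ is integrable.

Next we compute the mass of $\bar g$. Near infinity use harmonic coordinates $x$, rotated so that $u=x^n$, and let the indices $i,j$ run from $1$ to $n-1$. Terms quadratic in $k:=g-\delta$ do not affect the mass, and we omit them. Put $Q_0=1-t$ and $b=tk_{nn}/Q_0$, so that $Q=Q_0(1+b)$. In the coordinates $y=(x^1,\ldots,x^{n-1},Q_0^{-1/2}x^n)$, the metric $Q_0^{-1/(n-1)}\bar g$ equals $\delta+\bar k$, where $\bar k\in W^{2,q}_{-\tau}$ and
\[
\bar k_{ij}=k_{ij}+\tfrac{b}{n-1}\delta_{ij},\qquad\bar k_{in}=Q_0^{1/2}k_{in},\qquad\bar k_{nn}=k_{nn}-b+\tfrac{b}{n-1}.
\]
Let $U=\div k-D\tr k$ be the vector field in the mass integral of $g$, and let $\bar U$ be the corresponding field for $\bar k$ in the $y$ coordinates. In the frame $\partial/\partial x$ the components of $\bar U$ are
\[
\bar U_i=U_i-t\,\partial_nk_{in},\qquad\bar U_n=U_n-t(U_n+\partial_nk_{nn})=U_n+t\sum_i\partial_ik_{in}.
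\]
The last step uses $\Delta_gx^n=0$, in the form $2\sum_i\partial_ik_{in}+\partial_nk_{nn}-\sum_i\partial_nk_{ii}=0$. Thus $\bar U-U$ is the divergence of an antisymmetric tensor, and has no flux through closed hypersurfaces. Since $dy=Q_0^{-1/2}dx$, the metric $\delta+\bar k$ has mass $Q_0^{-1/2}m$. Hence $m(\bar g)\leq2m$.

Finally, as $R_{\bar g}\geq0$, there is a solution $0<\phi\leq1$ of $\frac{4(n-1)}{n-2}\Delta_{\bar g}\phi=R_{\bar g}\phi$ tending to $1$. The scalar-flat metric $\phi^{4/(n-2)}\bar g$ has mass
\[
m(\bar g)-\frac1{2(n-1)\omega_{n-1}}\int_M\left(\tfrac{4(n-1)}{n-2}|d\phi|^2_{\bar g}+R_{\bar g}\phi^2\right)dV_{\bar g}.
\]
This is nonnegative by the positive mass theorem, and \eqref{e:mass} follows from \eqref{e:Rbar}.
\end{proof}

The Ricci bound and the Sobolev inequality allow us to remove both $\phi$ and $\Lambda$ from this estimate.

\begin{proposition}[Gradient and Hessian bounds]\label{p:hess}
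The manifold $M$ is diffeomorphic to $\rr^n$, and
\begin{equation}\label{e:hess}
\Lambda\leq C,\qquad\int_M|\nabla^2\uu|^2\,dV\leq Cm.
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be asymptotically linear. The Bochner and Kato inequalities give $\Delta|\nabla u|\geq-(n-1)|\nabla u|$ weakly.

Suppose that $n=3$, so that $M\cong\rr^3$ by Proposition \ref{p:iso}. Theorem \ref{t:BKKS} gives $\int|\nabla\sqrt{|\nabla u|}|^2\leq4\pi m$. By \eqref{e:sob}, $\sqrt{|\nabla u|}-1$ is bounded in $L^6$, and hence $\fint_{B_1(x)}|\nabla u|\leq C$ for all $x$. Theorem \ref{t:local}(d) yields $\Lambda\leq C$, and then Theorem \ref{t:BKKS} yields the Hessian bound.

Now suppose that $n\geq4$. With $\phi$ as in Lemma \ref{l:mass}, let $\chi=(1-2\phi)_+$. This function has compact support, $\int|\nabla\chi|^2\leq Cm$, and by \eqref{e:sob}
\[
\int_M\chi^2\leq|\{\phi<\tfrac12\}|\leq Cm^{\frac n{n-2}}\leq Cm.
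\]
Integrating \eqref{e:bochner} against $\chi^2$ gives
\[
\int_M\chi^2|\nabla^2u|^2\leq C\Lambda^2\int_M(\chi^2+|\nabla\chi|^2)\leq C\Lambda^2m.
\]
Since $\chi+2\phi\geq1$, this and \eqref{e:mass} imply $\int|\nabla^2u|^2\leq C\Lambda^2m$.

The function $f=(|\nabla u|-1)_+$ therefore satisfies $\|f\|_{L^{2^*}}\leq C\Lambda\sqrt m$ and $\Delta f\geq-(n-1)\Lambda$. Applying Theorem \ref{t:local}(d) on balls of radius $\ell$, we find
\[
\Lambda-1\leq C\Lambda\left(\ell^{1-\frac n2}\sqrt m+\ell^2\right)=2C\Lambda\ell^2.
\]
For small $m$ we conclude that $\Lambda\leq1+C\ell^2$, which proves \eqref{e:hess}.

It follows that $\|A-I\|_{L^{2^*}}\leq C\sqrt m$, so the map $\uu/\Lambda$ has $\EE(y,\ell)\leq C\ell^2\leq\eta_0$ at every $y$. By Theorem \ref{t:CJN}, each $y$ has a neighborhood which $\uu$ maps diffeomorphically onto $\BE_\ell(\uu(y))$. Thus $\uu$ is a local diffeomorphism with the path lifting property. It is a covering of $\rr^n$, and hence a diffeomorphism.
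\end{proof}

\section{The Linear Almost Splitting Estimate}\label{sec5}

This section is local, and involves neither mass nor scalar curvature. All constants depend only on $n$, and $K$ is the constant of Theorem \ref{t:CJN}.

\begin{theorem}\label{t:linear}
There is $\eta_1(n)>0$ such that the following holds for $0<\eta\leq\eta_1$. Let $(M^n,g)$ be complete with $\Ric(g)\geq-(n-1)\eta g$, and let $\uu:B_{10K}(p)\to\rr^n$ be harmonic with $\fint_{B_{10K}(p)}|A-I|\leq\eta$. Then
\begin{equation}
\big|d(p,q)-|\uu(p)-\uu(q)|\big|\leq C\eta\qquad\text{for all }q\in B_1(p).
\end{equation}
\end{theorem}

We first normalize $\uu$. By \eqref{e:bochner} and Theorem \ref{t:local}(d), applied to $(A(a,a)-1)_+$ for unit vectors $a$, we have $A\leq(1+C\eta)I$ on $B_{5K}(p)$. After dividing $\uu$ by $1+C\eta$ and multiplying $\eta$ by a constant, we may assume that
\begin{equation}
h:=I-A\geq0\ \text{ on }B_{5K}(p),\qquad\fint_{B_{5K}(p)}v\leq\eta,\quad\text{where }v:=\tr h.
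\end{equation}
Now $\uu$ does not increase lengths, so only the upper bound for $d(p,q)$ remains to be proved. Note that $|h|\leq v\leq n$. We use $\EE$ as in \eqref{e:E}, and we fix
\[
\gamma=\frac2{n+2},\qquad\alpha=\frac1{n+4},\qquad\text{so that}\quad(1-\alpha)(1+\gamma)=1+\frac\gamma2.
\]
The first lemma will make quadratic errors negligible.

\begin{lemma}\label{l:quad}
For $y\in B_8(p)$ and $0<s\leq1$ we have $\fint_{B_{2s}(y)}v^2\leq C\EE(y,s)^{1+\gamma}$.
\end{lemma}

\begin{proof}
Write $\EE=\EE(y,s)$. By \eqref{e:bochner}, $2|\nabla^2\uu|^2\leq-\Delta v+C\eta$. Integrating against the cutoff of Theorem \ref{t:local}(e) gives $s^2\fint_{B_{4s}}|\nabla^2\uu|^2\leq C\EE$. Hence $\fint_{B_{4s}}(s^2|\nabla v|^2+v^2)\leq C\EE$. Theorem \ref{t:local}(c), applied to a cutoff multiple of $v$, now gives $(\fint_{B_{2s}}v^{2^*})^{2/2^*}\leq C\EE$. By H\"older's inequality,
\[
\fint_{B_{2s}}v^2\leq\Big(\fint_{B_{2s}}v\Big)^{\frac4{n+2}}\Big(\fint_{B_{2s}}v^{2^*}\Big)^{\frac2{2^*}\cdot\frac n{n+2}}\leq C\EE^{\frac{n+4}{n+2}}.\qedhere
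\]
\end{proof}

\textbf{Notation:} on an open set $U\subset B_{5K}(p)$ where $\uu$ is a diffeomorphism, we use $z=\uu$ as coordinates. Then $dz=J\,dV$, where $J=\sqrt{\det A}=1-\frac12v+O(v^2)$. The symbols $D$, $\div$, and $\Delta_0$ refer to Euclidean derivatives in $z$. For a vector field $X$ we set
\[
\LL X:=\tfrac12\left(DX+DX^T\right)-\tfrac12(\div X)I.
\]

The next lemma says that, up to small errors, $h$ is superharmonic and $h-\frac12vI$ is divergence free.

\begin{lemma}\label{l:test}
Let $F$ be a field of positive semidefinite matrices and $X$ a vector field, both smooth and compactly supported in $U$. Then
\begin{equation}\label{e:test}
\int_U\langle\Delta_0F+\LL X,h\rangle\,dV\leq C\eta\int_U|F|\,dV+C\int_U\left(|D^2F|+|DX|\right)v^2\,dV.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta$ act on matrices entrywise. By \eqref{e:bochner}, $\Delta h\leq C\eta I$, and so
\[
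\int\langle\Delta F,h\rangle\,dV=\int\langle F,\Delta h\rangle\,dV\leq C\eta\int|F|\,dV.
\]
Since the coordinates are harmonic, $\Delta F=A^{ij}D_iD_jF=\Delta_0F+O(v|D^2F|)$. This handles the term involving $F$.

Harmonicity also gives $\int\langle DX,A\rangle\,dV=\sum_j\int\langle\nabla X_j,\nabla u^j\rangle\,dV=0$, while $\int\langle DX,JI\rangle\,dV=\int\div X\,dz=0$. Now $JI-A=h-\frac12vI+O(v^2)$, and $\langle DX,h-\frac12vI\rangle=\langle\LL X,h\rangle$. Subtracting the two identities handles the term involving $X$.
\end{proof}

Test fields concentrated at a point show that averages of $v$ grow very slowly as the scale decreases.

\begin{lemma}\label{l:morrey}
If $\eta$ is small, then $\EE(y,s)\leq C\eta s^{-\alpha}$ for all $y\in B_8(p)$ and $\eta\leq s\leq1$.
\end{lemma}

\begin{proof}
We claim that there are $\lambda\in(0,\frac1{2K})$ and $\eta_2\in(0,\eta_0)$, depending only on $n$, such that for $s\leq1$,
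\begin{equation}\label{e:step}
\EE(y,s)\leq\eta_2\quad\Longrightarrow\quad\EE(y,\lambda s)\leq\lambda^{-\alpha}\EE(y,s).
\end{equation}
Since $\EE(y,1)\leq C\eta$ and $C\eta^{1-\alpha}\leq\eta_2$ for small $\eta$, iterating \eqref{e:step} proves the lemma for $s=\lambda^k\geq\eta$. The other radii follow by volume doubling.

To prove the claim, write $\EE=\EE(y,s)$, rescale $g$ and $\uu$ so that $s=1$, and arrange that $\uu(y)=0$. By Theorem \ref{t:CJN} we may use \eqref{e:test} on $U=B_2(y)$, with $\EE$ in place of $\eta$. Moreover $|B_2(y)|\geq|\BE_1|$, so $|B_{K\lambda}(y)|\geq c\lambda^n$. Set
\[
\varrho=(|z|^2+\lambda^2)^{1/2},\qquad\beta=n-2-\tfrac\alpha2,\qquad Y=\varrho^{-\beta}z,\qquad\Psi=-\tfrac\alpha4\varrho^{-\beta}I.
\]
We have $DY\leq\varrho^{-\beta}I$ and $\div Y\geq(n-\beta)\varrho^{-\beta}$, and therefore $\LL Y\leq\Psi$. Furthermore,
\[
\Delta_0\Psi\geq\tfrac\alpha4\beta(n-2-\beta)\varrho^{-\beta-2}I=c\varrho^{\frac\alpha2-n}I.
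\]

Let $\chi(z)$ be a cutoff supported in $\BE_1(0)$ and equal to $1$ on $\BE_{1/2}(0)$. Take $F=\chi(\Psi-\LL Y)\geq0$ and $X=\chi\Delta_0Y$. Since $\LL$ commutes with $\Delta_0$, the field $\Delta_0F+\LL X$ differs from $\chi\Delta_0\Psi$ only by terms containing derivatives of $\chi$, and these are bounded independently of $\lambda$. Also, as $1-J\leq Cv$,
\[
\int_U|F|\,dV\leq\int|F|\,dz+C(\lambda)\int_Uv\,dV\leq C+C(\lambda)\EE.
\]
Lemmas \ref{l:quad} and \ref{l:test} thus give
\[
\int_U\chi\varrho^{\frac\alpha2-n}v\,dV\leq C\EE+C(\lambda)\EE^{1+\gamma}.
\]
On $B_{K\lambda}(y)$ we have $\chi=1$ and $\varrho\leq2K\lambda$. Hence $\EE(y,\lambda)\leq C\lambda^{-\alpha/2}\EE+C(\lambda)\EE^{1+\gamma}$. Choosing first $\lambda$ and then $\eta_2$ small proves \eqref{e:step}.
\end{proof}

Test fields concentrated along a line will remove the factor $s^{-\alpha}$ for the one component of $h$ that measures length along that line.

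\begin{proof}[Proof of Theorem \ref{t:linear}]
Write $z=(z',z_n)$. We may assume that $\uu(p)=0$ and $\uu(q)=(0,L)$ with $0\leq L\leq1$. By Theorem \ref{t:CJN} with $s=5$ and $s=4$, $\uu$ is a diffeomorphism on $U=B_{10}(p)$, and $\uu(B_8(p))\supset\BE_4(0)$.

Let $|z|\leq3$ and $\eta\leq s\leq1$, and let $y\in B_8(p)$ be the point with coordinates $z$. Lemma \ref{l:morrey} gives $\EE(y,s)\leq C\eta s^{-\alpha}\leq C\eta^{1-\alpha}\leq\eta_0$. By Theorem \ref{t:CJN} and injectivity on $U$,
\begin{equation}\label{e:contain}
\text{the coordinate ball }\BE_s(z)\text{ lies in }B_{2s}(y).
\end{equation}
Together with Lemma \ref{l:quad}, this shows that
\begin{equation}\label{e:balls}
\int_{\BE_s(z)}dV\leq Cs^n,\quad\int_{\BE_s(z)}v\,dV\leq C\eta s^{n-\alpha},\quad\int_{\BE_s(z)}v^2\,dV\leq C\eta^{1+\frac\gamma2}s^n.
\end{equation}

Identify $z'$ with $(z',0)$, and now let $\varrho=(|z'|^2+\eta^2)^{1/2}$. Define $k=-\log\varrho$ if $n=3$, and $k=\varrho^{3-n}/(n-3)$ if $n\geq4$. In both cases $Dk=-\varrho^{1-n}z'$ and $\Delta_0k=-(n-1)\eta^2\varrho^{-n-1}$. Set
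\[
Y=kz',\qquad F_0=\varrho^{1-n}\left(\tfrac12\eta^2I+z'\otimes z'\right)\geq0,\qquad X_0=\Delta_0Y=(\Delta_0k)z'+2Dk.
\]
From $DY=k(I-e_n\otimes e_n)-\varrho^{1-n}z'\otimes z'$ we find that $F_0+\LL Y=-k\,e_n\otimes e_n$ if $n\geq4$. When $n=3$ there is an additional constant term $\frac12I$. In either case,
\begin{equation}
\Delta_0F_0+\LL X_0=(n-1)\eta^2\varrho^{-n-1}\,e_n\otimes e_n.
\end{equation}
Observe also that $|D^jF_0|\leq C\varrho^{3-n-j}$ and $|D^jX_0|\leq C\varrho^{2-n-j}$ for $j\leq2$. Apply Lemma \ref{l:test} to $\chi F_0$ and $\chi X_0$, where $\chi$ is a cutoff supported in $\BE_3(0)$ and equal to $1$ on $\BE_2(0)$. The result is
\[
\eta^2\int_{\BE_2(0)}\varrho^{-n-1}h_{nn}\,dV\leq C\int_{\BE_3(0)}\left(\varrho^{2-n}v+\eta\varrho^{3-n}+\varrho^{1-n}v^2\right)dV.
\]
For each dyadic $s\in[\eta,1]$, the part of $\BE_3(0)$ on which $\varrho$ is comparable to $s$ is covered by $C/s$ balls of radius $s$. By \eqref{e:balls}, the right side is at most
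\[
C\sum_s\left(\eta s^{1-\alpha}+\eta s^2+\eta^{1+\frac\gamma2}\right)\leq C\eta+C\eta^{1+\frac\gamma2}\log(1/\eta)\leq C\eta.
\]
On the tube $T=\{|z'|<\eta,\ 0\leq z_n\leq L\}$ we have $\varrho\leq2\eta$, and so $\int_Th_{nn}\,dV\leq C\eta^n$. By \eqref{e:balls} with $s=\eta$, we also have $\int_Tv^2\,dV\leq C\eta^n$.

Let $L(z')$ be the $g$-length of the segment $\{z'\}\times[0,L]$, and let $A'$ be the upper left $(n-1)\times(n-1)$ block of $A$. By Cramer's rule, $J\sqrt{g_{nn}}=\sqrt{\det A'}=J+\frac12h_{nn}+O(v^2)$. Therefore
\[
\int_{|z'|<\eta}(L(z')-L)\,dz'=\int_T\left(\sqrt{\det A'}-J\right)dV\leq C\eta^n,
\]
and one of these segments has length at most $L+C\eta$. By \eqref{e:contain} with $s=\eta$, its endpoints lie within $2\eta$ of $p$ and $q$. Thus $d(p,q)\leq L+C\eta$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec6}

We return to the convention of Section \ref{sec3}, and show that the harmonic coordinates give the desired Gromov-Hausdorff approximation. The map $\uu$ is proper. Orient $M$ so that $\uu$ has degree one, and let $J$ now denote its signed Jacobian. Set $f:=|A-I|+|J-1|$. Proposition \ref{p:hess} and \eqref{e:sob} give
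\begin{equation}\label{e:f}
\|\nabla f\|_{L^2}+\|f\|_{L^{2^*}}\leq C\sqrt m.
\end{equation}
Our first lemma says that $\uu$ is coarsely injective above the Schwarzschild radius.

\begin{lemma}\label{l:inj}
For all $z\in\rr^n$ and $s\geq m^{1/(n-2)}$, the set $\uu^{-1}(\BE_s(z))$ has diameter at most $Cs$.
\end{lemma}

\begin{proof}
It suffices to treat $s\geq C_1m^{1/(n-2)}$ with $C_1$ large. For any bounded measurable set $U$, \eqref{e:f} and the inequalities of H\"older and Young give
\begin{equation}\label{e:deg}
\int_UJ\,dV\geq|U|-C\sqrt m\,|U|^{\frac{n+2}{2n}}\geq\tfrac12|U|-Cm^{\frac n{n-2}}.
\end{equation}
If $U$ is a component of $\uu^{-1}(\BE_{2s}(z))$, the left side equals $|\BE_{2s}|$ times the degree of $\uu|_U$. For large $C_1$ each of these degrees exceeds $-1$, and so is nonnegative. Their sum is $1$. A component that meets $\uu^{-1}(\BE_s(z))$ contains a ball of radius $s/\Lambda$, so it has positive degree by \eqref{e:sob} and \eqref{e:deg}. Hence there is exactly one such component $U_0$.

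Inequality \eqref{e:deg} also shows that $\uu^{-1}(\BE_{3s}(z))$ has volume at most $Cs^n$. This set contains all balls of radius $s/\Lambda$ centered in $U_0$, so a maximal $(2s/\Lambda)$-separated subset of $U_0$ has at most $C$ points. Since $U_0$ is connected, its diameter is at most $Cs$.
\end{proof}

\textbf{Notation:} fix $r\geq\ell$, and put $\DD=\DD_1(m,r)$ and $\rho=(m/r)^{1/(n+1)}$. Then $\rho\leq\ell\leq r$ and
\begin{equation}\label{e:rho}
\sqrt{mr}\,\rho^{\frac{3-n}2}=r\rho^2=m\rho^{1-n}\leq\DD.
\end{equation}
The next lemma estimates $f$ along a chain of balls. It is the source of the logarithm in dimension three.

\begin{lemma}\label{l:trace}
Let $\rho\leq s\leq\ell$ and $N\geq1$. Suppose that $x_1,\ldots,x_k\in M$ satisfy $k\leq3r/s$ and $d(x_i,x_j)\geq s|i-j|/N$. Then
\begin{equation}
s^{1-n}\sum_i\int_{B_{Ns}(x_i)}f\,dV\leq C(N)\DD,
\end{equation}
where $C(N)$ may also depend on $n$ and $\theta$.
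\end{lemma}

\begin{proof}
Let $\zeta$ be the sum of the characteristic functions of these balls, and let $\varphi=\int G(\cdot,y)\zeta(y)\,dV_y$. Then $\int f\zeta=\int\langle\nabla f,\nabla\varphi\rangle\leq C\sqrt m\,\|\nabla\varphi\|_{L^2}$. By \eqref{e:sob} and Theorem \ref{t:local}(a),
\[
\|\nabla\varphi\|_{L^2}^2=\iint G(x,y)\zeta(x)\zeta(y)\leq C(N)s^{n+2}\sum_{i,j}(1+|i-j|)^{2-n}.
\]
The sum is at most $Cr/s$ if $n\geq4$, and at most $C(r/s)\log(e+r/s)$ if $n=3$. So the quantity to be estimated is bounded by $C(N)\sqrt{mr}\,s^{(3-n)/2}$ or by $C(N)\sqrt{mr\log(e+r/s)}$, respectively. Now use $s\geq\rho$ and \eqref{e:rho}, noting that $r/\rho=(r^5/m)^{1/4}$ when $n=3$.
\end{proof}

\begin{theorem}\label{t:dist}
If $x,y\in M$ and $\min\{d(x,y),|\uu(x)-\uu(y)|\}\leq r$, then
\begin{equation}
\big|d(x,y)-|\uu(x)-\uu(y)|\big|\leq C\DD.
\end{equation}
\end{theorem}

\begin{proof}
We first observe that if $N\geq1$ and $d(x',y')<N\rho$, then
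\begin{equation}\label{e:link}
\big|d(x',y')-|\uu(x')-\uu(y')|\big|\leq C(N)\Big(\rho^3+\rho^{1-n}\int_{B_{10KN\rho}(x')}f\,dV\Big).
\end{equation}
To see this, let $\eta=(N\rho)^2+\fint_{B_{10KN\rho}(x')}f$. If $\eta\leq\eta_1$, apply Theorem \ref{t:linear} at scale $N\rho$. Otherwise \eqref{e:link} is trivial, since its left side is at most $\Lambda N\rho$.

Put $L=|\uu(x)-\uu(y)|$. Suppose that $d(x,y)\leq L$, so that $d(x,y)\leq r$. Divide a minimizing geodesic from $x$ to $y$ into $\lceil d(x,y)/\rho\rceil$ equal pieces, and sum \eqref{e:link} over them. Lemma \ref{l:trace} with $s=\rho$ applies to the initial points of the pieces, and gives $L\leq d(x,y)+Cr\rho^2+C\DD$. By \eqref{e:rho} this is the desired estimate.

It remains to show that $d(x,y)\leq L+C\DD$ when $L\leq r$. We may assume that $\uu(x)=0$ and $\uu(y)=Le_n$. There are two cases.

Suppose first that $\rho\geq m^{1/n}$. Let $k=\max(1,\lceil L/\rho\rceil)$, and choose $x_i\in\uu^{-1}(iLe_n/k)$ with $x_0=x$ and $x_k=y$. Lemma \ref{l:inj} gives $d(x_i,x_{i+1})\leq C\rho$. If $k\geq2$, the gradient bound gives $d(x_i,x_j)\geq\rho|i-j|/(2\Lambda)$. We may thus sum \eqref{e:link} and apply Lemma \ref{l:trace} as before.

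Suppose instead that $\rho<s:=m^{1/n}$. Then $s\leq\ell$, and \eqref{e:rho} shows that $s\leq\DD$. By Lemma \ref{l:inj} we may assume that $L\geq s$. Let $T=\{|z'|<s,\ 0\leq z_n\leq L\}$. Choose points along the axis of $T$ with equal spacing between $s/2$ and $s$, and one preimage of each. By Lemma \ref{l:inj}, the balls of radius $Cs$ about these preimages cover $\uu^{-1}(T)$. Lemma \ref{l:trace} then gives
\begin{equation}\label{e:tube}
\int_{\uu^{-1}(T)}f\,dV\leq Cs^{n-1}\DD.
\end{equation}
For almost every $z'$, the set $\Gamma_{z'}=\{(u^1,\ldots,u^{n-1})=z'\}$ is a properly embedded $1$-manifold. Since $\uu$ is a chart near infinity, $\Gamma_{z'}$ has exactly one noncompact component, and along it $u^n$ runs from $-\infty$ to $\infty$. If $|z'|<s$, this component contains an arc in $\uu^{-1}(T)$ from $\{u^n=0\}$ to $\{u^n=L\}$. The endpoints of the arc lie within $Cs$ of $x$ and $y$, by Lemma \ref{l:inj}. With $A'$ as in Section \ref{sec5}, the coarea and degree formulas give
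\begin{align*}
\int_{|z'|<s}\mathcal{H}^1\left(\Gamma_{z'}\cap\uu^{-1}(T)\right)dz'&=\int_{\uu^{-1}(T)}\sqrt{\det A'}\,dV\\
&\leq\int_{\uu^{-1}(T)}(J+Cf)\,dV=|T|+C\int_{\uu^{-1}(T)}f\,dV.
\end{align*}
By \eqref{e:tube}, one of the arcs has length at most $L+C\DD$. Hence $d(x,y)\leq L+C\DD+Cs\leq L+C\DD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The topological statement is part of Proposition \ref{p:hess}. Normalize $\uu(p)=0$ and apply Theorem \ref{t:dist} with $2r$ in place of $r$. On $B_r(p)$ the map $\uu$ distorts distances by at most $\delta:=C\DD_1(m,2r)\leq C\DD_1(m,r)$. Its image lies in $\BE_{r+\delta}(0)$. Since $\uu$ is surjective, the same theorem shows that this image contains every $z$ with $|z|<r-\delta$. This proves \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:seq}]
Terms with $m_l=0$ are Euclidean and may be ignored. For some $\theta<1$ and all large $l$, we can increase $\kappa_l$ until $\kappa_lm_l^{2/(n-2)}=\theta\varepsilon_n$. Then $m_l/\kappa_l^2\to0$, and $\DD_{\kappa_l}(m_l,r)\to0$ for each fixed $r$. Theorem \ref{t:main} gives the result.
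\end{proof}

\section{Proof of Theorem \ref{t:sharp}}\label{sec7}

For part (i), we shorten one side of a Euclidean square by a perturbation that is supported in a thin tube and has vanishing linearized scalar curvature. In dimension three the profile is logarithmic, as in the drawstrings of Kazaras-Xu \cite{KX}.

\begin{proof}[Proof of part (i)]
Scale so that $\kappa=1$, and put $\rho=(\mu/r)^{1/(n+1)}$ and $L=r/4$. By the choice of $c$, we may assume that $\mu$ and $\rho/r$ are as small as we wish. Let $N=1$ if $n\geq4$, and let $N=\lfloor\log_4(r/\rho)\rfloor$ if $n=3$. Consider the scales $\mathcal{S}=\{2^j\rho:0\leq j<N\}$, the largest of which is $\sigma\leq\sqrt{\rho r}$. For a small constant $\epsilon(n)$ to be chosen, set
\[
a=\epsilon\rho^2N^{-1/2},\qquad\lambda=aN.
\]
Then $r\lambda\geq c\epsilon\DD_1(\mu,r)$. Since $\rho^{n+2}=\mu\rho/r$, the quantity $\lambda N\leq C\mu^{2/(n+2)}$ is small. In particular $\lambda^2\leq a$.

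Use coordinates $(z,t)\in\rr^{n-1}\times\rr$. Fix a smooth function $\zeta(z)$ supported in the unit ball with $\Delta\zeta(0)=1$, and a cutoff $\chi$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Define
\begin{gather*}
P=a\chi(t/L)\sum_{s\in\mathcal{S}}s^2\zeta(z/s),\qquad f=\Delta_zP,\qquad b=-(n-2)f-(n-1)\partial_t^2P,\\
g_0=e^{2f}|dz|^2+e^{2b}dt^2.
\end{gather*}
Write $T_s=\{|z|\leq s,\ |t|\leq2L\}$. The functions $f$ and $b$ are supported in $T_\sigma$, and for $j=1,2,3$,
\begin{equation}\label{e:fb}
|f|+|b|+r^2|\partial_t^2f|\leq C\lambda,\qquad|D^jf|+|D^jb|\leq Ca(|z|+\rho)^{-j}.
\end{equation}
The scalar curvature of $g_0$ is
\begin{align*}
R_0&=-2e^{-2f}\Delta_z\left((n-2)f+b\right)-2(n-1)e^{-2b}\partial_t^2f+O(|Df|^2+|Db|^2)\\
&=2(n-1)\left(e^{-2f}-e^{-2b}\right)\partial_t^2f+O(|Df|^2+|Db|^2).
\end{align*}
Since $N\sigma\leq Cr$, it follows that $|R_0|\leq Ca^2\sum_{s\in\mathcal{S}}s^{-2}\mathbf{1}_{T_s}$. Integrating first in $t$ shows that $\int_{T_s}|x-y|^{2-n}dy\leq Cs^2N$ for all $x$ and all $s\in\mathcal{S}$. Therefore
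\begin{equation}\label{e:R0}
\int|R_0|\leq Ca^2Nr\rho^{n-3}=C\epsilon^2\mu,\qquad\sup_x\int|x-y|^{2-n}|R_0(y)|\,dy\leq C\lambda^2.
\end{equation}

As $g_0$ is uniformly equivalent to $\delta$, its Green's function is at most $C|x-y|^{2-n}$. By \eqref{e:R0}, a Neumann series produces a solution of $\frac{4(n-1)}{n-2}\Delta_{g_0}\phi=R_0\phi$ that tends to $1$ at infinity and has $|\phi-1|\leq C\lambda^2$. Schauder estimates on balls of radius $\rho$, together with \eqref{e:fb}, give $\rho|D\phi|+\rho^2|D^2\phi|\leq Ca$. The metric $g=\phi^{4/(n-2)}g_0$ is complete, scalar-flat, and asymptotically flat. Its curvature is bounded by $Ca\rho^{-2}\leq C\epsilon$, and its mass is at most $C\int|R_0|\leq C\epsilon^2\mu$. We fix $\epsilon$ so that these bounds are at most $1$ and $\mu$, respectively.

Let $e\in\rr^{n-1}$ be a unit vector, and consider the square with vertices
\[
p_1=(0,0),\qquad p_2=(0,L),\qquad p_3=(Le,L),\qquad p_4=(Le,0).
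\]
Write $d_{ij}=d_g(p_i,p_j)$ and $\xi=\sigma/L+\sqrt\lambda$, which is small. We have $|g-\delta|\leq C\lambda$ everywhere, and $|g-\delta|\leq C\lambda^2$ outside $T_\sigma$. On the side $p_1p_2$ we have $b=-(n-2)\lambda$. Measuring the straight sides gives
\[
d_{12}\leq L(1-\lambda+C\lambda\xi),\qquad d_{23},\ d_{34},\ d_{41}\leq L(1+C\lambda\xi).
\]
A minimizing geodesic between opposite vertices has Euclidean length at most $\sqrt2L(1+C\lambda)$, so it stays within $C\sqrt\lambda L$ of the straight diagonal. It can therefore meet $T_\sigma$ only within Euclidean distance $C\xi L$ of its endpoint on the axis. Hence $d_{13},d_{24}\geq\sqrt2L(1-C\lambda\xi)$, and
\begin{equation}
d_{13}^2+d_{24}^2-d_{12}^2-d_{23}^2-d_{34}^2-d_{41}^2\geq(2-C\xi)\lambda L^2\geq\lambda L^2.
\end{equation}
For any four points of Euclidean space the left side is nonpositive. Our four points lie in $B_r(p_1)$, so $\lambda L^2\leq Cr\,d_{GH}(B_r(p_1),\BE_r(0))$. Since $r\lambda\geq c\DD_1(\mu,r)$, this completes the proof.
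\end{proof}

For part (ii), we attach a long cusp-like well to a Schwarzschild manifold near its photon sphere.

\begin{proof}[Proof of part (ii)]
The metric $g=V(r)^{-1}dr^2+r^2g_{S^2}$ has Ricci eigenvalues $-V'/r$ and $-V'/(2r)+(1-V)/r^2$, and scalar curvature $2r^{-2}(1-V-rV')$. Thus $R_g\geq0$ and $\Ric(g)\geq-2g$, provided that
\begin{equation}\label{e:V}
0<V\leq1,\qquad V'\leq2r,\qquad V+rV'\leq1.
\end{equation}
For small $\epsilon>0$, define $\mu>0$ by $27\mu^2=(1-\epsilon)^3$. Let $V_0$ be the Lipschitz function that is linear on $[\epsilon,2\epsilon]$ and satisfies
\[
V_0=1\ \text{ on }[0,\epsilon],\qquad V_0=\epsilon+r^2\ \text{ on }[2\epsilon,\mu^{1/3}],\qquad V_0=1-\frac{2\mu}{r}\ \text{ on }[\mu^{1/3},\infty).
\]
It satisfies \eqref{e:V} almost everywhere, and so does $V_0(r/\lambda)$ for each $\lambda\geq1$. Let $V$ be the average of these functions against a smooth probability density in $\lambda$ that is compactly supported in $(1,1+\epsilon)$.

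Then $V$ is smooth, satisfies \eqref{e:V}, and equals $1$ near $r=0$. For large $r$ it equals $1-2m/r$ with $m<(1+\epsilon)\mu$. So $g$ is a complete asymptotically flat metric on $\rr^3$, and
\[
27m^2<(1+\epsilon)^2(1-\epsilon)^3<1.
\]
Since $V\leq\epsilon+r^2$ on $[4\epsilon,\frac12]$, the distance $D_\epsilon$ from the origin to the sphere $\{r=\frac12\}$ tends to infinity as $\epsilon\to0$.

The rescaled metrics $D_\epsilon^{-2}g$ satisfy the Ricci bound with $\kappa=D_\epsilon^2$ and have mass $m/D_\epsilon\to0$. The product of $\kappa$ and the squared mass remains below $\frac1{27}$. Their unit balls about the origin are foliated by round distance spheres of radius at most $1/(2D_\epsilon)$, and hence converge to the interval $[0,1]$.
\end{proof}

\end{document}
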